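\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\Abs}[1]{\Vert#1\Vert}
\newcommand{\jump}[1]{\llbracket#1\rrbracket}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\mM}{{\mathfrak M}}
\newcommand{\pv}{\mathrm{p.v.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Global existence of interfacial gravity waves without surface tension}
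\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the interface between two perfect fluids in three space dimensions, with the heavier fluid below and no surface tension. The Kelvin-Helmholtz instability makes this problem ill-posed in Sobolev spaces. We prove that every small, localized and analytic initial condition nevertheless gives rise to a global solution. It stays analytic in a fixed complex neighborhood of the real space, decays like $1/t$ and scatters. The supremum of the shear is not expected to be integrable in time, but the shear is integrable at each fixed point: the wave leaves behind the short unstable modes that it has amplified. The proof uses a radius of analyticity that depends on position and is consumed only where the wave passes. All the estimates are uniform in the densities. As applications, we show that the water waves equations describe air-water interfaces, and the Boussinesq approximation describes internal waves, with errors that are controlled for all times.
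\end{abstract}

\section{Introduction}

\subsection{General setting and overview of the results}

This paper deals with gravity waves at the interface between two incompressible, inviscid fluids that fill the three-dimensional space. The heavier fluid lies below, each flow is irrotational, and both are at rest at infinity.

If the upper density vanishes, this is the water waves problem, for which Wu \cite{Wu11} and Germain, Masmoudi and Shatah \cite{GMS} proved that small localized data lead to global solutions. If the upper density is positive, the motion creates a jump $\jump{V^\pm}$ of the tangential velocity, which excites the Kelvin-Helmholtz instability. Without surface tension, the equations are then ill-posed in Sobolev spaces \cite{Ebin,ITT,KL,Wu06}. A surface tension $\sigma>0$ restores local well-posedness \cite{AM,CCS,SZ}. Lannes \cite{Lannes} showed that the lifespan does not degenerate with $\sigma$ under the criterion
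\begin{equation}\label{crit}
\jump{-\partial_z P^\pm}>\frac{(\rho^+\rho^-)^2}{4\sigma(\rho^++\rho^-)^2}\,{\mathfrak c}(\zeta)\,\abs{\jump{V^\pm}}_\infty^4 ,
\end{equation}
where $P^\pm$ and $\rho^\pm$ are the pressures and densities, and ${\mathfrak c}(\zeta)$ is a geometric constant. When $\sigma=0$, this criterion allows no shear at all. Lannes stressed the resulting paradox: interfacial waves seem to need surface tension in order to exist, although it has no visible effect on their motion.

For $\sigma=0$, the known unsteady solutions are mainly of two kinds (see the survey \cite{BL}). Analytic data give solutions on a finite time interval \cite{SSBF,SS}. Near a uniform shear these are expected to become singular \cite{Moore}, and some do \cite{DR,CO}. There are also global solutions near a uniform shear \cite{DR,BSW}, but only half of their data can be prescribed, the other half being tuned to cancel the unstable modes. Two questions remain.
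\begin{enumerate}
\item[$\sharp1$] Can an interfacial wave persist for all times without surface tension, if its initial position and velocity are both prescribed freely?
\item[$\sharp2$] For how long can the air above a water wave be neglected when no surface tension controls the instability?
\end{enumerate}

Our main result (Theorem \ref{main}) answers $\sharp1$ for two fluids of infinite depth: \emph{all small, localized, analytic data give global solutions, which remain analytic and scatter}. To our knowledge, this is the first global existence result for an open set of data in the two-fluid problem without surface tension. For the same data, the answer to $\sharp2$ is ``forever'' (Corollary \ref{coro}).

Here is the mechanism. In suitable units, a short wave of frequency $\xi$ on a shear $\jump{V^\pm}$ has a time frequency $\tau$ given, up to a Doppler shift, by
$$
\tau^2=\abs{\xi}-\rho^+\rho^-(\jump{V^\pm}\cdot\xi)^2 .
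$$
Its growth rate is thus at most of order $\abs{\jump{V^\pm}}\abs{\xi}$, and the radius of analyticity decreases at a speed of order $\abs{\jump{V^\pm}}$. For a wave of size $\eps$, dispersion gives at best $\abs{\jump{V^\pm}}_\infty\sim\eps/t$. A radius that depends on time only is therefore exhausted when $\log t\sim1/\eps$.

However, short gravity waves hardly move, since their group velocity tends to zero as $\abs{\xi}\to\infty$. They only feel the shear at their own location $x$. The main wave is near $x$ for a time of order $\abs{x}$, with an amplitude of order $\eps/\abs{x}$. We shall prove that, accordingly,
\begin{equation}\label{integr}
\sup_{x\in\R^2}\int_0^\infty\abs{\jump{V^\pm}(t,x)}\,dt\lesssim\eps .
\end{equation}
Each point thus gives up only a small amount of analyticity, and the wave then moves on to fresh fluid. In the language of \cite{HM}, the instability is convective in the frame of the wave.

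\subsection{The equations}

The interface is the graph $z=\zeta(t,x)$, $x\in\R^2$. The lower and upper fluids carry the signs $+$ and $-$, and $\jump{f^\pm}=f^+-f^-$. From now on the densities are normalized by $\rho^++\rho^-=1$, and $A=\rho^+-\rho^-$ is the Atwood number. Let $\psi^\pm$ be the traces of the two velocity potentials, and $\psi=\rho^+\psi^+-\rho^-\psi^-$. As in \cite[\S1.2]{Lannes}, the Euler equations reduce to
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\dt\zeta=\cG\psi,\\[1mm]
\displaystyle\dt\psi+Ag\zeta+\frac12\Big\llbracket\rho^\pm\Big(\abs{\nabla\psi^\pm}^2-\frac{(\cG\psi+\nabla\zeta\cdot\nabla\psi^\pm)^2}{1+\abs{\nabla\zeta}^2}\Big)\Big\rrbracket=0,
\end{array}\right.
\end{equation}
where $\cG\psi$ is the common normal velocity, multiplied by $\sqrt{1+\abs{\nabla\zeta}^2}$.

The velocities are given by the Biot-Savart law. Set $\Sigma(x)=(x,\zeta(x))$, $\chi=\psi^+-\psi^-$ and $\omega=\partial_2\chi\,\partial_1\Sigma-\partial_1\chi\,\partial_2\Sigma$. The average of the two velocities on the interface is
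\begin{equation}\label{BS}
W(x)=\frac1{4\pi}\,\pv\int_{\R^2}\frac{\omega(x')\times(\Sigma(x)-\Sigma(x'))}{\abs{\Sigma(x)-\Sigma(x')}^3}\,dx',
\end{equation}
and one has
\begin{equation}\label{traces}
\cG\psi=W\cdot(-\nabla\zeta,1),\quad
\partial_j\psi^\pm=W\cdot\partial_j\Sigma\pm\tfrac12\partial_j\chi,\quad
\partial_j\psi=\tfrac12\partial_j\chi+A\,W\cdot\partial_j\Sigma .
\end{equation}
If $\zeta=0$, then $W=(0,0,\abs{D}\chi/2)$. For small $\nabla\zeta$, the last relation therefore determines $\nabla\chi$ from $\nabla\psi$ by a Neumann series.

\subsection{Nondimensionalized equations}

Given a length $\ell$, we measure $x$, $z$ and $\zeta$ in units of $\ell$, and time in units of $\sqrt{\ell/(Ag)}$. This replaces $Ag$ by $1$ in (\ref{euler}) and leaves $A$ as the only parameter, with $\rho^\pm=(1\pm A)/2$. With $\Lambda=\abs{D}^{1/2}$, $v=\Lambda\psi$ and $U=(\zeta,v)$, the equations become
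\begin{equation}\label{eq}
\cL U=(N_1,\Lambda N_2),\qquad \cL U:=(\dt\zeta-\Lambda v,\ \dt v+\Lambda\zeta).
\end{equation}
Here $N_1=\cG\psi-\abs{D}\psi$, and $-N_2$ is the last term on the left of the second equation in (\ref{euler}). The case $A=1$ is the water waves problem. The case $A=0$ is the Boussinesq limit, in which the density difference acts only through buoyancy.

\subsection{Description of the results and organization of the paper}

Section \ref{prelim} introduces a decreasing family of complex tubes whose radius depends on $x$, and studies half-derivatives in these tubes. Section \ref{nonlin} contains the multilinear estimates on $N_1$ and $N_2$. Section \ref{linear} gives the energy estimate for $\cL$, a localized dispersive estimate and a normal form. The main theorem is stated and proved in Section \ref{sectmain}, and applications follow in Section \ref{appl}.

One difficulty should be pointed out. The energy estimate needs the sharp pointwise decay of the solution in the whole curved tube, whereas Fourier methods only give it in a flat tube. We bridge the gap in \S\ref{transfer}, using the fact that linear gravity waves satisfy the local equation $\dt^4u+\Delta u=0$.

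Several tools come from elsewhere. Letting the radius of analyticity decrease at a rate dictated by the solution goes back to Chemin \cite{Chemin}; see \cite{PZ} for a global result and \cite{ABZ} for water waves. Strips of variable width were used for the Muskat problem in \cite{CCFG}. Our radius is close in spirit to the ghost weight of Alinhac \cite{Alinhac}. The normal form is that of Shatah \cite{Shatah}. The way we combine it with the scaling and rotation symmetries follows the work on water waves \cite{Wu11,GMS}.

\subsection{Basic notations}

- We write $X=x+iY\in\C^2$, $r=\abs{x}$ and, for $t\geq0$, $T=1+t$.\\
- The norm of $L^q(\R^2)$ is $\abs{\cdot}_q$. For holomorphic functions, $\nabla$ is the complex gradient.\\
- $\mM$ is the set of the three multipliers $\Lambda$, $\partial_1\Lambda^{-1}$, $\partial_2\Lambda^{-1}$, all of order $1/2$. Note that $\nabla\psi$ and $\abs{D}\psi$ are obtained by applying them to $v$.\\
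- $\Gamma^\alpha$ is a product of $\abs{\alpha}$ vector fields among
$$
\partial_1,\qquad\partial_2,\qquad\Theta=X_1\partial_2-X_2\partial_1,\qquad S=\tfrac t2\dt+X\cdot\nabla .
$$
The commutator of such a field with an element of $\mM$ is in the span of $\mM$.\\
- We fix $\gamma=1/100$ and $p=100$.\\
- The letter $c$ denotes an absolute integer, a number of lost derivatives, which may increase from line to line.

\section{Preliminary results}\label{prelim}

\subsection{The tubes}

We shall prove that the solution is bounded by a multiple of
$$
b(t,x)=\frac{r^2}{(T^2+r^2)^{3/2}}+T^{-11/10}.
$$
For a small constant $\kappa>0$, define the radius
$$
R(t,x)=1+\kappa\int_t^\infty b(s,x)\,ds=R_\flat(t)+\kappa\Big(1-\frac{T}{\sqrt{T^2+r^2}}\Big),
$$
where $R_\flat(t)=1+10\kappa T^{-1/10}$. Direct computation gives $1<R\leq1+11\kappa$ and
\begin{gather}
T^{-11/10}\leq b\leq2/T,\qquad\dt b\leq0,\qquad\dt R=-\kappa b,\label{b1}\\
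\abs{\nabla R}\leq\kappa\sqrt{b/T},\qquad0\leq R-R_\flat\leq\kappa\min(1,r^2/T^2).\label{b2}
\end{gather}
Moreover $\abs{\nabla b}\lesssim T^{-3/2}\sqrt b$. Hence, for $\abs{s}\leq2$,
\begin{equation}\label{slow}
b^s(t,x)\approx b^s(t,x')\ \mbox{ if }\abs{x-x'}\leq\sqrt T,\qquad\sup_xb^s\lesssim T^{1/5}\inf_xb^s .
\end{equation}

Let $\Omega_t=\{x+iY:\abs{Y}<R(t,x)\}$. A \emph{slice} is a graph $M=\{x+i\varrho(x)y\}$, where $y\in\R^2$ is fixed with $\abs{y}<1$. The slice is \emph{curved} if $\varrho=R(t,\cdot)$ and \emph{flat} if $\varrho=R_\flat(t)$. Norms on $M$ are taken with respect to $dx$. For $F$ holomorphic in $\Omega_t$ and $\theta\geq0$, we set
$$
F_y(x)=F(x+iR(t,x)y),\qquad d=1-\abs{y},\qquad
\Abs{F}_{(\theta)}^2=\int_{\abs{y}<1}d^{\,\theta}\abs{F_y}_2^2\,dy .
$$
The associated scalar product is $\langle\cdot,\cdot\rangle_{(\theta)}$. In $\Abs{b^sF}_{(\theta)}$, the weight is evaluated at $(t,x)$. In this section the constants do not depend on $t$ or $\kappa$.

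\begin{lemma}\label{cauchy}
Let $\theta\geq0$ and $\abs{s}\leq2$.
\begin{enumerate}
\item[(1)] One has $\Abs{b^s\nabla F}_{(\theta+2)}\lesssim\Abs{b^sF}_{(\theta)}$.
\item[(2)] Let $F^*(x)=\sup_{\abs{Y}<R(t,x)}\abs{F(x+iY)}$. For some $c=c(\theta)$,
$$
\abs{F^*}_2+\abs{\langle x\rangle^{1/2}F^*}_\infty\lesssim\sum_{\abs{\alpha}\leq c}\Abs{\Gamma^\alpha F}_{(\theta)} .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The ball of $\C^2$ with center $X=x+iRy$ and radius $d/10$ lies in $\Omega_t$, and the weights $d$ and $b$ are essentially constant on it. The quantity $d^2\abs{\nabla F(X)}^2$ is bounded by the average of $\abs{F}^2$ over this ball. Integration in $X$ gives (1).

For (2), fix an integer $J>2+\theta/2$. Let $n_F(x)$ be the sum, for $j\leq J$, of the norms $\Abs{\nabla^jF}_{(\theta)}$ restricted to $\abs{x'-x}\leq1$. The mean value inequality gives $\abs{\nabla^jF(X)}\lesssim d^{-2-\theta/2}n_F(x)$. Taylor's formula at order $J$ on the segment from $x$ to $X$ then yields $F^*\lesssim n_F$, and the $L^2$ bound follows.

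The tube is invariant under simultaneous rotation of $x$ and $Y$, which is generated by $\Theta$. Sobolev's inequality in the rotation angle $\vartheta$ gives
$$
\sup_{\abs{x}=r}n_F^2\lesssim\int_0^{2\pi}(n_F^2+n_{\Theta F}^2)(r\cos\vartheta,r\sin\vartheta)\,d\vartheta .
$$
A given point lies in the unit disc centered at $(r\cos\vartheta,r\sin\vartheta)$ for a set of angles of measure $O(\langle r\rangle^{-1})$. This proves the $L^\infty$ bound.
\end{proof}

\subsection{Nonlocal operators in the tubes}

All our nonlocal operators have the form
\begin{equation}\label{C}
\cC(x)=\pv\int K(x-x')\prod_{j=1}^k\big(f_j(x)-f_j(x')\big)\,g(x')\,dx',
\end{equation}
with a kernel of one of two types:
\begin{enumerate}
\item[(a)] $k=1$, and $K(h)=\abs{h}^{-5/2}$ or $K(h)=h_j\abs{h}^{-7/2}$;
\item[(b)] $K(h)=h_j\abs{h}^{-k-3}$ with $k$ even, or $K(h)=\abs{h}^{-k-2}$ with $k$ odd.
\end{enumerate}
Up to constants, type (a) with $g=1$ gives the multipliers of $\mM$, and type (a) with general $g$ gives $[\Lambda,f_1]g$. Type (b) arises from the expansion of (\ref{BS}). We extend $K$ to complex arguments close to the real ones by $\abs{h}^2=h\cdot h$.

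\begin{lemma}\label{deform}
Let $f_j$ and $g$ be holomorphic in $\Omega_t$ and bounded in all smaller tubes. For type (b), assume also that $g$ is square integrable in these tubes. Then $\cC$ extends holomorphically to $\Omega_t$. On a slice it is given by (\ref{C}), with $x$, $x'$ and $dx'$ replaced by
$$
X=x+i\varrho(x)y,\qquad X'=x'+i\varrho(x')y,\qquad(1+iy\cdot\nabla\varrho(x'))\,dx' .
$$
\end{lemma}

\begin{proof}
Replace $iy$ in this formula by $\eta\in\C^2$, with $\abs{\mathrm{Re}\,\eta}<(1-\abs{\mathrm{Im}\,\eta})/10$. The points $x'+\varrho(x')\eta$ stay in $\Omega_t$. The integral is holomorphic in $\eta$, because it converges absolutely in case (a) and its leading singularity is odd in case (b). For real $\eta$ it equals $\cC(x+\varrho(x)\eta)$, by a change of variables. We obtain a holomorphic extension of $\cC$ near each fiber of the tube. These neighborhoods are convex and invariant under conjugation, so the extensions agree on their overlaps.
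\end{proof}

\begin{lemma}\label{mult}
Let $\theta\geq0$ and $\abs{s}\leq2$.
\begin{enumerate}
\item[(1)] For $m\in\mM$, one has $\Abs{b^smF}_{(\theta+1)}\lesssim\Abs{b^sF}_{(\theta)}$.
\item[(2)] The function $e_y=(\Lambda F)_y-\Lambda(F_y)$ satisfies
$$
\Big(\int d^{\,2}\abs{e_y}_2^2\,dy\Big)^{1/2}\lesssim\kappa T^{-1/2}\Abs{b^{1/2}F}_{(1)} .
$$
\item[(3)] If $\abs{f}+\abs{\nabla f}\leq b$ in $\Omega_t$, then $\Abs{b^{-1/2}[\Lambda,f]g}_{(\theta)}\lesssim\Abs{b^{1/2}g}_{(\theta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{deform},
$$
\abs{(mF)_y(x)}\lesssim\int\abs{F_y(x)-F_y(x-h)}\,\abs{h}^{-5/2}\,dh .
$$
We split the integral at $\abs{h}=d$ and $\abs{h}=\sqrt T$, and use Minkowski's inequality with (\ref{slow}). The region $\abs{h}>\sqrt T$ contributes a factor $T^{-1/4}$, which compensates for the variation of the weight. Therefore
\begin{equation}\label{half}
\abs{b^s(mF)_y}_2\lesssim d^{1/2}\abs{b^s(\nabla F)_y}_2+d^{-1/2}\abs{b^sF_y}_2 ,
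\end{equation}
and (1) follows from Lemma \ref{cauchy}(1).

For (2), the difference between the deformed kernel and the flat one is bounded by $\abs{h}^{-5/2}\sup_{[x,x-h]}\abs{\nabla R}$. By (\ref{b2}), this supremum is $O(\kappa T^{-1/2}b(t,x)^{1/2})$ if $\abs{h}\leq\sqrt T$. Otherwise it is $O(\kappa T^{-1/2+1/20}\inf b^{1/2})$. We conclude as in (1), with $s=1/2$.

For (3), the kernel is $O(b(t,x)\min(\abs{h},1)\abs{h}^{-5/2})$ if $\abs{h}\leq\sqrt T$, which is integrable in $h$. The remaining part has operator norm $O(T^{-5/4})$ on $L^2$, and $T^{-5/4}\leq\inf b$.
\end{proof}

\section{Analysis of the nonlinear terms}\label{nonlin}

Throughout this section, $A$ may be any complex number with $\abs{A}<2$, and the unknowns may be complex valued.

\subsection{Multilinear expansion}

We write $N_j=\sum_{k\geq2}N_j^{(k)}$, where $N_j^{(k)}$ is homogeneous of degree $k$. It has degree $j$ in $\psi$ and degree $k-j$ in $\zeta$. We use the same notation for the associated $k$-linear map, symmetrized among the arguments of each kind.

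\begin{proposition}\label{multilin}
On any slice $M$, and for any $1\leq l\leq k$,
$$
\abs{N_j^{(k)}(f_1,\dots,f_k)}_{L^2(M)}\leq C^k\abs{\nabla f_l}_{L^2(M)}\prod_{i\neq l}\abs{\nabla f_i}_{W^{1,p}(M)} .
$$
\end{proposition}

\begin{proof}
We use the following estimate on Calder\'on commutators \cite{CMM,CJ,Muscalu}. If $1<q<\infty$ and $a_0,\dots,a_n$ are functions on $\R$ with primitives $A_0,\dots,A_n$, then for any $0\leq l\leq n$,
$$
\Big\vert\,\pv\int\prod_{j=1}^n\frac{A_j(s)-A_j(s')}{s-s'}\,\frac{a_0(s')}{s-s'}\,ds'\Big\vert_{L^q(\R)}\leq C_q^{n+1}\abs{a_l}_{L^q}\prod_{j\neq l}\abs{a_j}_{L^\infty}.
$$

Consider an operator (\ref{C}) of type (b) on a slice. Put $x'=x-\tau e$, with $e\in{\mathbb S}^1$ and $\tau\in\R$, and let $\delta f$ denote the increment of $f$ between the two points. By the parity and homogeneity of $K$,
$$
\cC=\frac12\int_{{\mathbb S}^1}de\ \pv\int_\R K\Big(e+iy\frac{\delta\varrho}{\tau}\Big)\prod_{j=1}^k\frac{\delta f_j}{\tau}\ g(X')\,(1+iy\cdot\nabla\varrho(x'))\,\frac{d\tau}{\tau}.
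$$
Expand $K$ in powers of $\delta\varrho/\tau=O(\kappa)$, and apply the commutator estimate on each line of direction $e$. It follows that $\cC$, as a multilinear function of $(\nabla f_1,\dots,\nabla f_k,g)$, is bounded with norm $C^{k+1}$ into $L^q(M)$ when one argument is in $L^q(M)$ and the others are in $L^\infty(M)$. Here $q=2$ or $q=p$.

Since $W^{1,p}\subset L^\infty$ and $\nabla$ acts on $\cC$ by the Leibniz rule, we obtain two properties, each with norm $C^{k+1}$:
\begin{itemize}
\item $\cC$ maps arguments in $W^{1,p}(M)$ to $W^{1,p}(M)$;
\item it maps into $L^2(M)$ if one argument is in $L^2(M)$ and the others are in $W^{1,p}(M)$.
\end{itemize}
Products have the same two properties, and they are stable under composition.

The expansion of (\ref{BS}) in powers of $\zeta$ is a series of such operators, applied to products of $\nabla\zeta$ and $\nabla\chi$, with geometrically bounded coefficients. The map $\nabla\chi\mapsto(W\cdot\partial_j\Sigma)_j$ has no term of degree zero in $\zeta$. Hence the Neumann series for $\nabla\chi$, and then the series for $\cG\psi$, $\nabla\psi^\pm$ and $N_2$, are dominated by scalar power series with positive radius of convergence. This gives the bound $C^k$.
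\end{proof}

\subsection{The quadratic and cubic terms}

The Dirichlet-Neumann operators of the two fluids, for the upward normal, are $\pm\abs{D}+G_1(\zeta)+O(\zeta^2)$. The first order term is \cite{CS}
\begin{equation}\label{G1}
G_1(\zeta)\psi=-\abs{D}(\zeta\abs{D}\psi)-\nabla\cdot(\zeta\nabla\psi)=-[\abs{D},\zeta]\abs{D}\psi-\nabla\zeta\cdot\nabla\psi .
\end{equation}
Equating the two normal velocities gives, up to cubic terms,
$$
\psi^\pm=\pm\psi-2\rho^\mp\abs{D}^{-1}G_1(\zeta)\psi,\qquad\cG\psi=\abs{D}\psi+AG_1(\zeta)\psi .
$$
Inserting this in (\ref{euler}), we find
\begin{align}
N_1^{(2)}&=AG_1(\zeta)\psi,\qquad N_2^{(2)}=-\frac A2\big(\nabla\psi\cdot\nabla\psi-(\abs{D}\psi)^2\big),\label{quad}\\
N_2^{(3)}&=(1-A^2)\nabla\psi\cdot\nabla\abs{D}^{-1}G_1(\zeta)\psi+(\abs{D}\psi)\big(A^2G_1(\zeta)\psi+\nabla\zeta\cdot\nabla\psi\big).\label{cub}
\end{align}
The first term of (\ref{cub}) carries the Kelvin-Helmholtz instability. It is of order one in $\zeta$, so that it loses $3/2$ derivatives in (\ref{eq}), with a coefficient that is quadratic in the velocity.

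\subsection{Symmetries}\label{sym}

The equations are invariant under translations, rotations, and the scaling $U\mapsto\lambda^{-1}U(\lambda^{1/2}t,\lambda x)$. Each homogeneous part of $N_j$ is covariant under these groups. Write $\Gamma^\alpha U=(\zeta_\alpha,\Lambda\psi_\alpha)$. Then $\Gamma^\alpha N_j^{(k)}(U)$ is a sum, with bounded coefficients, of at most $(Ck)^{\abs{\alpha}}$ terms
\begin{equation}\label{leib}
N_j^{(k)}(f_1,\dots,f_k),\qquad f_i=\zeta_{\alpha_i}\mbox{ or }\psi_{\alpha_i},\qquad\sum\abs{\alpha_i}\leq\abs{\alpha}.
\end{equation}
Moreover $\cL S=(S+\frac12)\cL$, and the other fields commute with $\cL$.

\section{Linear estimates and normal form}\label{linear}

\subsection{The energy estimate}

We define an energy, a dissipation, and a norm for source terms:
\begin{align*}
\cE(U)&=\Abs{\zeta}_{(2)}^2+\Abs{v}_{(2)}^2+\kappa^4\Abs{b\zeta}_{(1)}^2,\\
\cD(U)&=\kappa\Abs{b^{1/2}\zeta}_{(1)}^2+\kappa\Abs{b^{1/2}v}_{(1)}^2+\kappa^5\Abs{b^{3/2}\zeta}_{(0)}^2,\\
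\cS(f,g)&=\Abs{b^{-1/2}f}_{(3)}+\Abs{b^{1/2}f}_{(2)}+\Abs{b^{-1/2}g}_{(2)} .
\end{align*}
Lowering $\theta$ by one amounts to gaining half a derivative. The last terms of $\cE$ and $\cD$ are there to control the Kelvin-Helmholtz term.

\begin{proposition}\label{energy}
Let $\kappa$ be small enough. Let $U^0$ be holomorphic in $\Omega_0$, and let $f(t)$, $g(t)$ be holomorphic in $\Omega_t$. If the right-hand side below is finite, the solution of $\cL U=(f,\Lambda g)$, $U(0)=U^0$, is holomorphic in $\Omega_t$, and
$$
\sup_{t\geq0}\frac{\cE(U)}{T^{2\gamma}}+\int_0^\infty\frac{\cD(U)}{T^{2\gamma}}\,dt\leq C(\kappa)\Big(\cE(U^0)+\int_0^\infty\frac{\cS(f,g)^2}{T^{2\gamma}}\,dt\Big).
$$
\end{proposition}

\begin{proof}
We first check holomorphy. The proof of (\ref{half}) and Cauchy's inequality show that $\Lambda$ has norm $O(\eta^{-1/2})$ from $L^2$ of a tube of radius $\varrho$ to $L^2$ of the tube of radius $\varrho-\eta$. Thus $\Lambda^k$ has norm at most $(Ck/\eta)^{k/2}$, and the series for $e^{\pm it\Lambda}$ converges between these spaces. Since the tubes decrease with time, Duhamel's formula shows that $U(t)$ is holomorphic in $\Omega_t$. It also shows that $U$ is absolutely continuous in time in any smaller tube. The computation below is therefore legitimate with $R-\eta$ in place of $R$. Its constants are uniform in $\eta$, and Fatou's lemma allows us to take $\eta=0$.

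In the variables $(x,Y)$, the norm $\Abs{\cdot}_{(\theta)}$ has density $R^{-2}(1-\abs{Y}/R)^\theta$. Since $\dt R=-\kappa b$, we get for $\theta=1,2$
$$
\frac d{dt}\Abs{F}_{(\theta)}^2=2\,\mathrm{Re}\langle\dt F,F\rangle_{(\theta)}-\theta\Big\Vert\sqrt{\tfrac{\kappa b}R}F\Big\Vert_{(\theta-1)}^2+(\theta+2)\Big\Vert\sqrt{\tfrac{\kappa b}R}F\Big\Vert_{(\theta)}^2 .
$$
Using (\ref{b1}) and $R\leq2$, we deduce
$$
\frac{d\cE}{dt}+\frac12\cD\leq\frac{C\kappa}T\cE+I_1+I_2+I_3,
$$
where
\begin{align*}
I_1&=2\,\mathrm{Re}\big(\langle\Lambda v,\zeta\rangle_{(2)}-\langle\Lambda\zeta,v\rangle_{(2)}\big),\qquad I_2=2\kappa^4\,\mathrm{Re}\langle\Lambda v,b^2\zeta\rangle_{(1)},\\
I_3&=2\,\mathrm{Re}\big(\langle f,\zeta\rangle_{(2)}+\langle\Lambda g,v\rangle_{(2)}+\kappa^4\langle f,b^2\zeta\rangle_{(1)}\big).
\end{align*}
- \emph{Control of $I_1$.} This term would vanish if $(\Lambda F)_y$ were equal to $\Lambda(F_y)$. Lemma \ref{mult}(2) therefore gives $\abs{I_1}\lesssim(\kappa/T)^{1/2}\cD^{1/2}\cE^{1/2}$.\\
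- \emph{Control of $I_2$.} By Lemma \ref{mult}(1),
$$
\abs{I_2}\lesssim\kappa^4\Abs{b^{1/2}\Lambda v}_{(2)}\Abs{b^{3/2}\zeta}_{(0)}\lesssim\kappa\cD .
$$
- \emph{Control of $I_3$.} We use the Cauchy-Schwarz inequality and the bound $\Abs{b^{-1/2}\Lambda g}_{(3)}\lesssim\Abs{b^{-1/2}g}_{(2)}$. This gives $\abs{I_3}\leq C(\kappa)\cS\cD^{1/2}$.

For small $\kappa$ we obtain $\frac d{dt}\cE+\frac14\cD\leq\frac{2\gamma}T\cE+C(\kappa)\cS^2$. It remains to multiply by $T^{-2\gamma}$ and integrate.
\end{proof}

\subsection{A localized dispersive estimate}

For $\iota=\pm1$, let $u_\iota=\zeta+i\iota v$ and $L_\iota=\dt+i\iota\Lambda$. Then (\ref{eq}) reads
$$
L_\iota u_\iota=N_1+i\iota\Lambda N_2 .
$$
Since $[x\cdot\nabla,\Lambda]=-\frac12\Lambda$, any function $u(t,x)$ satisfies
\begin{equation}\label{profile}
x\cdot\nabla\big(e^{i\iota t\Lambda}u\big)=e^{i\iota t\Lambda}\big(Su-\tfrac t2L_\iota u\big).
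\end{equation}
We set $[f]=\sum_{j\leq5}\abs{\Theta^jf}_{H^6(\R^2)}$. The next lemma is proved in Appendix \ref{appdisp}.

\begin{lemma}\label{disp}
Let $m$ be a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree in $[0,2]$. If $x\cdot\nabla f=f_1+f_2$, then for $t\geq1$ and $x\in\R^2$,
$$
\abs{me^{\pm it\Lambda}f(x)}\lesssim b(t,x)\big([f]+[f_1]+[x\cdot\nabla f_1]\big)+t^{-1}[f_2].
$$
\end{lemma}

\subsection{The normal form}

By (\ref{quad}), the quadratic part of $N_1+i\iota\Lambda N_2$ is a sum, over $\iota_1,\iota_2=\pm1$, of bilinear multipliers $Q(u_{\iota_1},u_{\iota_2})$. We do not display the dependence of $Q$ on the three signs. Let $\xi=\xi_1+\xi_2$ be the output frequency, and let $B$ be the bilinear multiplier whose symbol is that of $Q$ divided by $i\phi$, with
$$
\phi=\iota\abs{\xi}^{1/2}-\iota_1\abs{\xi_1}^{1/2}-\iota_2\abs{\xi_2}^{1/2}.
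$$
Then
\begin{equation}\label{NF}
L_\iota B(f,g)=Q(f,g)+B(L_{\iota_1}f,g)+B(f,L_{\iota_2}g).
\end{equation}
The symbol of $B$ is homogeneous and rotation invariant, so the fields $\Gamma$ act on $B$ by a Leibniz rule. The following bound is proved in Appendix \ref{appNF}.

\begin{lemma}\label{bilin}
For $q=2$ and $q=p$, one has
$$
\abs{B(f,g)}_q+\abs{B(g,f)}_q\lesssim\abs{f}_{W^{2,q}}\abs{g}_{W^{2,p}}.
$$
\end{lemma}

\section{Main results}\label{sectmain}

\subsection{Global existence and scattering}

\begin{theorem}\label{main}
Let $R_0>1$. There exist $N\in{\mathbb N}$, $\eps_0>0$ and $C>0$ with the following property. Let $A\in[0,1]$. Let $\zeta^0$ and $\psi^0$ be real functions on $\R^2$ that extend holomorphically to $\{\abs{Y}<R_0\}$, with
$$
\eps:=\sup_{\abs{Y}<R_0}\big\vert\langle x\rangle^N(\zeta^0,\psi^0)(x+iY)\big\vert_2\leq\eps_0 .
$$
Then the two-fluid equations (\ref{eq}) have a real solution $(\zeta,\psi)$, defined for all $t\in\R$, with initial condition $(\zeta^0,\psi^0)$. It is holomorphic in $\{\abs{Y}<1\}$ at all times and has the following properties.
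\begin{enumerate}
\item[(1)] For $\abs{Y}<1$, and with $T=1+\abs{t}$,
$$
\big\vert(\zeta,\nabla\zeta,\nabla\psi,\abs{D}\psi)(t,x+iY)\big\vert\leq C\eps\Big(\frac{\abs{x}^2}{(T^2+\abs{x}^2)^{3/2}}+\frac1{T^{11/10}}\Big).
$$
\item[(2)] There exist functions $u^{\pm\infty}$ such that, for $\pm t\geq0$,
$$
\sup_{\abs{Y}<1}\big\vert\big((\zeta+i\Lambda\psi)(t)-e^{-it\Lambda}u^{\pm\infty}\big)(\cdot+iY)\big\vert_2\leq C\eps^2T^{-1/2}.
$$
\item[(3)] On any time interval containing $0$, it is the only solution that is holomorphic in some tube $\{\abs{Y}<\varrho\}$ and continuous in time for the norm $\sup_{\abs{Y}<\varrho}\abs{(\zeta,\psi)(\cdot+iY)}_{H^3}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The data form a ball in a Banach space, and no relation is imposed between $\zeta^0$ and $\psi^0$. A small Gaussian hump released from rest is admissible. Since $R_0$ may be close to $1$, the total loss of analyticity over all times can be made as small as desired by reducing $\eps_0$.
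\end{remark}

\subsection{Proof of Theorem \ref{main}}

By the symmetry $(t,\psi)\mapsto(-t,-\psi)$, it suffices to consider $t\geq0$. We fix $\kappa$ so that Proposition \ref{energy} holds and $1+11\kappa<\min(R_0,2)$. From now on, constants may depend on $\kappa$. They are uniform for complex $A$ with $\abs{A}<2$. We take $N=6n$, where $n$ is large compared with all the integers $c$ below.

\subsubsection{The functional space}

Let $\cX$ be the Banach space of complex valued functions $U(t,X)$, holomorphic in $X\in\Omega_t$, for which $\Abs{U}=\Abs{U}_E+\Abs{U}_L+\Abs{U}_P$ is finite. Here
\begin{align*}
\Abs{U}_E^2&=\sum_{\abs{\alpha}\leq6n}\Big(\sup_{t\geq0}\frac{\cE(\Gamma^\alpha U)}{T^{2\gamma}}+\int_0^\infty\frac{\cD(\Gamma^\alpha U)}{T^{2\gamma}}\,dt\Big),\\
\Abs{U}_L&=\sum_{\abs{\alpha}\leq5n}\ \sup_{t\geq0}\ \sup_{M\ \mathrm{flat}}T^{1-4\gamma}\abs{\Gamma^\alpha\cL U}_{L^2(M)},\\
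\Abs{U}_P&=\sum_{\abs{\alpha}\leq4n}\ \sum_{m\in\mM\cup\{1\}}\ \sup_{t\geq0}\ \sup_{\Omega_t}\frac{\abs{m\Gamma^\alpha U}}{b}.
\end{align*}
Time derivatives are taken in the sense of distributions.

For $U$ in a small ball of $\cX$, let $\widetilde U=\cT U$ be the solution of the linear problem
$$
\cL\widetilde U=(N_1(U),\Lambda N_2(U)),\qquad\widetilde U(0)=U^0:=(\zeta^0,\Lambda\psi^0).
$$
Our goal is the estimate
\begin{equation}\label{goal}
\Abs{\cT U}\lesssim\eta:=\eps+\Abs{U}^2 .
\end{equation}

We record two consequences of the definition of $\cX$. By Lemmas \ref{cauchy} and \ref{mult}, on any slice $M$,
\begin{equation}\label{L2}
\abs{m\Gamma^\alpha U}_{L^2(M)}\lesssim\Abs{U}T^\gamma\qquad(\abs{\alpha}\leq6n-c,\ m\in\mM\cup\{1\}).
\end{equation}
For $\abs{\alpha}\leq3n$, the norm $\Abs{U}_P$ and interpolation with (\ref{L2}) give
\begin{align}
\abs{\zeta_\alpha}+\abs{\nabla\zeta_\alpha}+\abs{\nabla\psi_\alpha}+\big\vert\abs{D}\psi_\alpha\big\vert&\lesssim\Abs{U}\,b\quad\mbox{ in }\Omega_t,\label{low}\\
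\abs{(\nabla\zeta_\alpha,\nabla\psi_\alpha)}_{W^{1,p}(M)}&\lesssim\Abs{U}T^{-1+3\gamma}.\label{lowp}
\end{align}

\subsubsection{Estimates on the source terms}

\begin{lemma}\label{source}
Let $\Abs{U}$ be small, and set $\delta(t)=\sum_{\abs{\beta}\leq6n}\cD(\Gamma^\beta U)^{1/2}$. Then
\begin{equation}\label{S1}
\cS(\Gamma^\alpha N_1,\Gamma^\alpha N_2)\lesssim\Abs{U}\,\delta(t)\qquad(\abs{\alpha}\leq6n).
\end{equation}
Moreover, on any slice and for $\abs{\alpha}\leq6n-c$,
\begin{equation}\label{S2}
\abs{\Gamma^\alpha N_j}_{L^2(M)}\lesssim\Abs{U}^2T^{-1+4\gamma},\qquad
\abs{\Gamma^\alpha(N_j-N_j^{(2)})}_{L^2(M)}\lesssim\Abs{U}^3T^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
In a term (\ref{leib}), we call \emph{high} one argument with the largest $\abs{\alpha_i}$. All the other arguments have $\abs{\alpha_i}\leq3n$ and satisfy (\ref{low}) and (\ref{lowp}). By Proposition \ref{multilin}, a term of degree $k$ with high argument $f$ is bounded in $L^2(M)$ by
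\begin{equation}\label{gen}
\big(C\Abs{U}T^{-1+3\gamma}\big)^{k-1}\abs{\nabla f}_{L^2(M)} .
\end{equation}
Together with (\ref{L2}), this proves (\ref{S2}) after summation in $k$.

We turn to (\ref{S1}). Denote the high argument by $\zeta$ or $\psi$. Lemmas \ref{cauchy}(1) and \ref{mult}(1) give
\begin{equation}\label{high}
\Abs{b^{1/2}\nabla\zeta}_{(3)}+\Abs{b^{3/2}\nabla\zeta}_{(2)}+\Abs{b^{1/2}(\nabla\psi,\abs{D}\psi)}_{(2)}\lesssim\delta .
\end{equation}
We show that each term of degree $k$ contributes at most $C^k\Abs{U}^{k-1}\delta$ to $\cS$. To lighten the notation, we omit the factor $C^k\Abs{U}^{k-1}$ below.

\medbreak
\noindent\emph{(i) Terms for which the weights are not needed.} By (\ref{b1}) and (\ref{high}),
$$
\Abs{\nabla\zeta}_{(3)}+\Abs{\nabla\psi}_{(2)}\lesssim T^{0.55}\delta,\qquad\Abs{\nabla\zeta}_{(2)}\lesssim T^{1.65}\delta .
$$
We also have $b^{-1/2}\leq T^{0.55}$ and $b^{1/2}\lesssim T^{-0.5}$. Integrating (\ref{gen}) in $y$, we obtain the following bounds.
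\begin{center}
\begin{tabular}{lll}
Term & Norm & Bound\\ \hline
$N_1^{(k)}$, $k\geq3$ & $\Abs{b^{-1/2}\,\cdot\,}_{(3)}$ & $T^{0.55-1.94+0.55}\delta$\\
$N_1^{(k)}$, $k\geq3$ & $\Abs{b^{1/2}\,\cdot\,}_{(2)}$ & $T^{-0.5-1.94+1.65}\delta$\\
$N_1^{(2)}$, $\psi$ high & $\Abs{b^{1/2}\,\cdot\,}_{(2)}$ & $T^{-0.5-0.97+0.55}\delta$\\
$N_2^{(k)}$, $k\geq4$ & $\Abs{b^{-1/2}\,\cdot\,}_{(2)}$ & $T^{0.55-2.91+1.65}\delta$\\
$N_2^{(3)}$, $\psi$ high & $\Abs{b^{-1/2}\,\cdot\,}_{(2)}$ & $T^{0.55-1.94+0.55}\delta$
\end{tabular}
\end{center}
All these exponents are negative. Four cases remain.

\medbreak
\noindent\emph{(ii) $N_1^{(2)}$ with $\zeta$ high.} We use the first expression in (\ref{G1}). Both $G_1(\zeta)\psi$ and $\nabla\abs{D}^{-1}G_1(\zeta)\psi$ are sums of terms $m_1m_2(\zeta w)$. Here $m_1,m_2\in\mM$, and $w$ is a component of $(\nabla\psi,\abs{D}\psi)$, so that $\abs{w}\lesssim b$. Applying Lemma \ref{mult}(1) twice gives
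\begin{align}
\Abs{b^{-1/2}m_1m_2(\zeta w)}_{(3)}&\lesssim\Abs{b^{1/2}\zeta}_{(1)}\lesssim\delta,\nonumber\\
\Abs{b^{1/2}m_1m_2(\zeta w)}_{(2)}&\lesssim\Abs{b^{3/2}\zeta}_{(0)}\lesssim\delta .\label{KH}
\end{align}

\noindent\emph{(iii) $N_1^{(2)}$ with $\psi$ high, in the norm $\Abs{b^{-1/2}\,\cdot\,}_{(3)}$.} We use the second expression in (\ref{G1}), and $[\abs{D},\zeta]=\Lambda[\Lambda,\zeta]+[\Lambda,\zeta]\Lambda$. Points (1) and (3) of Lemma \ref{mult} bound the norm by $\Abs{b^{1/2}(\nabla\psi,\abs{D}\psi)}_{(2)}\lesssim\delta$.

\medbreak
\noindent\emph{(iv) $N_2^{(2)}$.} This is a pointwise product, so (\ref{low}) and (\ref{high}) suffice.

\medbreak
\noindent\emph{(v) $N_2^{(3)}$ with $\zeta$ high.} By (\ref{cub}), this is a sum of terms $w'\,m_1m_2(\zeta w)$ and $w'w\,\partial_j\zeta$, with $\abs{w}+\abs{w'}\lesssim b$. Their norms $\Abs{b^{-1/2}\,\cdot\,}_{(2)}$ are bounded by (\ref{KH}) and (\ref{high}) respectively.
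\end{proof}

Duhamel's formula is covariant under the symmetries of \S\ref{sym}. Hence $\Gamma^\alpha\widetilde U$ solves the linear problem with a source that is a combination of the $(\Gamma^\beta N_1,\Lambda\Gamma^\beta N_2)$, $\abs{\beta}\leq\abs{\alpha}$. Its initial condition is $\Gamma^\alpha U^0$, where $S$ acts as $X\cdot\nabla$. Cauchy's inequalities give $\cE(\Gamma^\alpha U^0)\lesssim\eps^2$. Proposition \ref{energy} and Lemma \ref{source} now yield
\begin{equation}\label{EL}
\Abs{\widetilde U}_E+\Abs{\widetilde U}_L\lesssim\eta .
\end{equation}

It remains to bound $\Abs{\widetilde U}_P$. For $t\leq1$, this follows from (\ref{EL}) and Lemmas \ref{cauchy} and \ref{mult}, because $b\approx1$.

\subsubsection{Decay on the flat slices}\label{flat}

Fix $Y$, and consider the functions $x\mapsto u_\iota(t,x+iY)$ for the times at which $\abs{Y}<R_\flat(t)$. These times form an interval starting at $0$. On this slice, Fourier multipliers act in the usual way. The real scaling and rotation fields differ from $S$ and $\Theta$ by bounded multiples of $\nabla$.

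We first derive a weak decay estimate for $U$ at a higher order. Let $\abs{\alpha}\leq5n-c$ and $f=e^{i\iota t\Lambda}\Gamma^\alpha u_\iota$. By (\ref{profile}), (\ref{L2}) and the definition of $\Abs{U}_L$,
$$
[f]+[x\cdot\nabla f]\lesssim\Abs{U}T^{4\gamma}.
$$
Lemma \ref{disp} with $f_1=0$ gives $\abs{\Gamma^\alpha u_\iota}_\infty\lesssim\Abs{U}T^{-1+4\gamma}$. For $t\leq1$ this follows from Sobolev's embedding. By interpolation with (\ref{L2}),
\begin{equation}\label{weak}
\abs{\Gamma^\alpha u_\iota}_p\lesssim\Abs{U}T^{-1+6\gamma}\qquad(\abs{\alpha}\leq5n-c).
\end{equation}

Now set $B_\iota=\sum_{\iota_1,\iota_2}B(u_{\iota_1},u_{\iota_2})$ and $h_\iota=\widetilde u_\iota-B_\iota$. By (\ref{NF}),
\begin{align*}
L_\iota h_\iota={}&(N_1-N_1^{(2)})+i\iota\Lambda(N_2-N_2^{(2)})\\
&-\sum_{\iota_1,\iota_2}\big(B(L_{\iota_1}u_{\iota_1},u_{\iota_2})+B(u_{\iota_1},L_{\iota_2}u_{\iota_2})\big).
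\end{align*}
We apply Lemma \ref{bilin}, placing the factors $L_\iota u_\iota$ in $L^2$. With (\ref{L2}), (\ref{S2}) and (\ref{weak}), we obtain for $\abs{\alpha}\leq5n-c$
\begin{equation}\label{NFest}
T^{-1}\abs{\Gamma^\alpha B_\iota}_2+\abs{\Gamma^\alpha B_\iota}_p+\abs{L_\iota\Gamma^\alpha h_\iota}_2\lesssim\Abs{U}^2T^{-3/2}.
\end{equation}
Integration in time gives $\abs{\Gamma^\alpha h_\iota}_2\lesssim\eta$, with no growth.

Let $\abs{\alpha}\leq4n$ and $f=e^{i\iota t\Lambda}\Gamma^\alpha h_\iota$. By (\ref{profile}), we have $x\cdot\nabla f=f_1+f_2$ with
$$
f_1=e^{i\iota t\Lambda}S\Gamma^\alpha h_\iota,\qquad f_2=-\tfrac t2e^{i\iota t\Lambda}L_\iota\Gamma^\alpha h_\iota .
$$
Using (\ref{profile}) once more for $f_1$, we find
$$
[f]+[f_1]+[x\cdot\nabla f_1]\lesssim\eta,\qquad[f_2]\lesssim\eta T^{-1/2}.
$$
Lemma \ref{disp} therefore bounds $m\Gamma^\alpha h_\iota$ by $C\eta b$. The contribution of $B_\iota$ is $O(\eta T^{-3/2})$, by (\ref{NFest}) and Sobolev's embedding. We have proved that, for any product $m$ of at most four elements of $\mM$,
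\begin{equation}\label{flatdecay}
\abs{m\Gamma^\alpha\widetilde u_\iota(t,x+iY)}\lesssim\eta\,b(t,x)\qquad(\abs{\alpha}\leq4n,\ \abs{Y}<R_\flat(t)).
\end{equation}

\subsubsection{Decay in the whole tube}\label{transfer}

Fix $\abs{\alpha}\leq4n$ and $m\in\mM\cup\{1\}$. Set
$$
F_j=(i\iota\Lambda)^jm\Gamma^\alpha\widetilde u_\iota\quad(0\leq j\leq4),\qquad Q_j=L_\iota F_j .
$$
These functions satisfy a \emph{local} system,
\begin{equation}\label{local}
\dt F_j=-F_{j+1}+Q_j\quad(0\leq j\leq3),\qquad F_4=-\Delta F_0 .
\end{equation}
By (\ref{EL}), (\ref{S2}) and Lemmas \ref{cauchy} and \ref{mult}, we have in all of $\Omega_t$, for $\abs{\beta}\leq2$,
\begin{equation}\label{rough}
\abs{\Gamma^\beta F_j}\lesssim\eta\langle x\rangle^{-1/2}T^\gamma,\qquad\abs{Q_j}+\abs{\nabla Q_j}\lesssim e:=\eta\langle x\rangle^{-1/2}T^{-1+4\gamma}.
\end{equation}

Let $X=x+iY\in\Omega_t$ and $X_\flat=x+iYR_\flat/R$. The estimate (\ref{flatdecay}) holds at $X_\flat$ for $F_0,\dots,F_3$. By (\ref{b2}),
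\begin{equation}\label{length}
\abs{X-X_\flat}\lesssim\min(1,r^2/T^2).
\end{equation}
If $r\leq10T^{1/3}$, then (\ref{rough}) gives $\abs{F_0(X)-F_0(X_\flat)}\lesssim\eta T^{-4/3+\gamma}\lesssim\eta b$, as desired.

Assume now that $r\geq10T^{1/3}$. Then $e\lesssim\eta T^{-7/6+4\gamma}\lesssim\eta b$. On the segment $[X_\flat,X]$ we have $\abs{X\cdot X}\approx r^2$. Any holomorphic function $G$ satisfies
$$
(X\cdot X)\nabla G=X\big(SG-\tfrac t2\dt G\big)+X^\perp\Theta G,\qquad X^\perp=(-X_2,X_1).
$$
With $\mu=\max(1,T/r)$, this implies
$$
\abs{\nabla G}\lesssim\mu\abs{\dt G}+r^{-1}(\abs{SG}+\abs{\Theta G}).
$$
We apply this inequality to $G=F_j$, and use (\ref{local}) and (\ref{rough}):
$$
\abs{\nabla F_j}\lesssim\mu(\abs{F_{j+1}}+e)\qquad(0\leq j\leq3).
$$
We then apply it to the components of $\nabla F_0$:
$$
\abs{F_4}\lesssim\abs{\nabla^2F_0}\lesssim\mu(\abs{\nabla F_1}+e)\lesssim\mu^2(\abs{F_2}+e).
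$$
The vector ${\bf F}=(F_0,F_1,F_2,F_3/\mu)$ therefore satisfies, along the segment,
$$
\abs{\nabla{\bf F}}\lesssim\mu^2(\abs{{\bf F}}+e),
$$
where $\mu$ is treated as a constant. By (\ref{length}), the segment has length $O(\mu^{-2})$. Gronwall's lemma gives
$$
\abs{F_0(X)}\lesssim\abs{{\bf F}(X_\flat)}+e\lesssim\eta b .
$$
Thus $\Abs{\widetilde U}_P\lesssim\eta$, and (\ref{goal}) is proved.

\subsubsection{Construction of the solution}\label{constr}

The difference $\cT U-\cT0$ solves the linear problem with zero data, so (\ref{goal}) gives
$$
\Abs{\cT0}\lesssim\eps,\qquad\Abs{\cT U-\cT0}\lesssim\Abs{U}^2 .
$$
The map $\cT$ is given by a power series in $U$, and these bounds hold on a ball of the \emph{complex} space $\cX$. By Cauchy's formula on complex lines, $\cT$ has Lipschitz constant $O(\eps)$ on the ball of radius $C\eps$. If $C$ is large and $\eps_0$ is small, it maps this ball into itself and has a fixed point $U$ there. For real data and real $A$, the iterates of $0$ are real, and so is $U$.

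We set $\psi=\psi^0+\int_0^t(N_2-\zeta)\,dt'$. Then $\Lambda\psi=v$, and $(\zeta,\psi)$ solves the two-fluid equations. Point (1) follows from $\Abs{U}_P\lesssim\eps$ and $R>1$. By (\ref{NFest}), the function $e^{it\Lambda}h_{+1}$ converges in $L^2$ on each slice $\abs{Y}<1$, with an error $O(\eps^2T^{-1/2})$. The term $B_{+1}$ satisfies the same bound. This proves (2).

For (3), consider a second solution that agrees with ours at a time $t_0$. We may assume that $\varrho\leq1$. Since $H^3\subset W^{2,p}$, the gradients of both solutions are small in $W^{1,p}$ on the slices $\abs{Y}<\varrho$, for $t$ close to $t_0$. Let $D(t,s)$ be the supremum over $\abs{Y}<s$ of the $L^2$ norm of the difference of the two pairs $(\zeta,\psi)$. Proposition \ref{multilin} and Cauchy's inequality give
$$
D(t,s)\leq\frac{C}{s'-s}\int_{t_0}^tD(t',s')\,dt'\qquad(s<s'\leq\varrho).
$$
Iterating $k$ times with steps $\varrho/(2k)$, we get $D(t,\varrho/2)\lesssim(Ck(t-t_0)/\varrho)^k/k!$. This tends to zero if $t-t_0$ is small. By analyticity, the two solutions then agree in the whole tube for a short time. A continuity argument completes the proof. \qed

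\begin{remark}
The proof of Proposition \ref{multilin} and (\ref{lowp}) show that $\nabla\chi-2\nabla\psi$ is $O(\eps^2T^{-3/2})$ in $W^{1,p}$. The jump of the velocity is thus $O(\eps b)$. Since $\int_0^\infty b\,dt\leq11$, this proves (\ref{integr}).
\end{remark}

\section{Applications}\label{appl}

The uniformity in $A$ allows us to compare different two-fluid systems for all times. Fix data as in Theorem \ref{main}. Let $U_A$ be the solution with Atwood number $A$, and let $U_{\rm lin}$ be the solution of $\cL U=0$ with the same data.

\begin{corollary}\label{coro}
For all $A,A'\in[0,1]$, $t\in\R$ and $x\in\R^2$,
$$
\abs{U_A-U_{\rm lin}}\leq C\eps^2\,b(\abs{t},x),\qquad\abs{U_A-U_{A'}}\leq C\abs{A-A'}\,\eps^2\,b(\abs{t},x).
$$
The same estimates hold for the corresponding differences of $\nabla\zeta$, $\nabla\psi$ and $\abs{D}\psi$.
\end{corollary}

\begin{proof}
The contraction of \S\ref{constr} depends holomorphically on $A$, with bounds that are uniform for $\abs{A}<2$. Its fixed point is therefore holomorphic in $A$. Moreover $U_{\rm lin}=\cT0$ does not depend on $A$, and $\Abs{U_A-U_{\rm lin}}\lesssim\eps^2$. The second estimate follows from Cauchy's inequality in $A$.
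\end{proof}

\subsection{Air-water interfaces}

Take $A'=1$, so that $\abs{A-A'}=2\rho^-$. The two-fluid solution differs from the water waves solution by $O(\rho^-\eps^2/(1+\abs{t}))$ for all times. The results of \cite{Pusateri,Lannes} on this limit apply to Sobolev data and do not require smallness. They are local in time, however, and they need a surface tension that is large compared with $(\rho^-)^2$. For small analytic waves, neither restriction is necessary.

\subsection{Internal waves}

Take $A'=0$. By (\ref{quad}) the quadratic terms vanish in this limit, while by (\ref{cub}) the Kelvin-Helmholtz term is at its strongest. The Boussinesq approximation is nevertheless valid for all times, with an error $O(A\eps^2/(1+\abs{t}))$. This gives a second resolution of the paradox discussed in \cite{Lannes}. There, gravity and surface tension prevent the short waves from growing. Here the criterion (\ref{crit}) fails and short waves may grow, but dispersion removes the shear before they have grown too much.

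\subsection{Limits of the result}

Theorem \ref{main} does not contradict the ill-posedness results, since the data must be analytic and small compared with their radius of analyticity. The infinite depth is used through the scaling field $S$, so the finite depth setting of \cite{Lannes} is not covered. The dimension also matters. For a one-dimensional interface, the heuristic count leading to (\ref{integr}) gives $\eps\abs{x}^{1/2}$ instead of $\eps$. We therefore do not expect the theorem to hold in that case, but we have no proof of breakdown.

\appendix

\section{Proof of Lemma \ref{disp}}\label{appdisp}

Let $K=[f]+[f_1]+[x\cdot\nabla f_1]$ and $K'=[f_2]$. We use a dyadic partition of unity in frequency. On the piece $\abs{\xi}\approx\lambda$, we take polar coordinates $\abs{\xi}=\lambda\rho$, with the angle $\vartheta$ measured from $x$. This piece is bounded by $\lambda\langle\lambda\rangle^{-4}\abs{I_\lambda}$, where
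$$
I_\lambda=\int_{1/2}^2\int_0^{2\pi}e^{i(\lambda r\rho\cos\vartheta\pm\tau\sqrt\rho)}g(\rho,\vartheta)\,d\vartheta\,d\rho,\qquad\tau=t\sqrt\lambda .
$$
The amplitude $g$ is compactly supported in $\rho\in(1/2,2)$. It satisfies $\partial_\rho g=g_1+g_2$, and in the space $L^2_\rho H^5_\vartheta$ we have
$$
\abs{g}+\abs{g_1}+\abs{\partial_\rho g_1}\lesssim K+\abs{g_2}\mbox{-terms},
$$
in the following precise sense. The function $\partial_\rho g$ is a sum of smooth multiples of three amplitudes, built from $f$, $f_1$ and $f_2$. The first is $O(K)$ and has a $\rho$-derivative $O(K+K')$. The second is $O(K)$ together with its $\rho$-derivative. The third is $O(K')$. We let $g_1$ be the sum of the first two and $g_2$ the third.

If $\tau\leq1$, we use $\abs{I_\lambda}\lesssim K$. These pieces contribute $O(Kt^{-2})$ in total. Assume from now on that $\tau\geq1$.

\medbreak
\noindent\emph{(i) The case $\lambda r\leq\tau/10$.} The $\rho$-derivative of the phase is of size $\tau$ for all $\vartheta$. We integrate by parts once in $\rho$, and a second time in all the terms that do not contain $g_2$. This gives
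$$
\abs{I_\lambda}\lesssim K\tau^{-2}+K'\tau^{-1}.
$$

\noindent\emph{(ii) The case $\lambda r>\tau/10$.} Stationary phase in $\vartheta$ writes $I_\lambda$, up to an error $O(K\tau^{-3/2})$, as a combination of the two integrals
$$
(\lambda r)^{-1/2}\int e^{i(\lambda r\rho\cos\vartheta_0\pm\tau\sqrt\rho)}\rho^{-1/2}g(\rho,\vartheta_0)\,d\rho,\qquad\vartheta_0=0,\pi .
$$
If $\lambda r\geq10\tau$, one integration by parts bounds them by $C(K+K')\tau^{-3/2}$. If $\lambda r\leq10\tau$, we use van der Corput's lemma. The second derivative of the phase is of size $\tau$, so the bound is $C(K+K')\tau^{-1}$.

\medbreak
The last case occurs for a bounded number of dyadic values, with $\lambda\approx t^2/r^2$. They contribute at most
$$
C(K+K')\,t^{-1}\lambda^{1/2}\langle\lambda\rangle^{-4}\lesssim(K+K')\,t^{-1}\min\Big(\frac tr,\frac{r^2}{t^2}\Big)\lesssim(K+K')\,b .
$$
All the other pieces sum to $O(Kt^{-3/2}+K't^{-1})$. Since $t^{-3/2}\lesssim b\lesssim t^{-1}$, the lemma follows. \qed

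\section{Proof of Lemma \ref{bilin}}\label{appNF}

By (\ref{G1}) and (\ref{quad}), the symbol of $Q$ is a combination, with bounded coefficients, of
$$
q_1=\frac{\xi\cdot\xi_2-\abs{\xi}\abs{\xi_2}}{\abs{\xi_2}^{1/2}},\qquad
q_2=\abs{\xi}^{1/2}\,\frac{\xi_1\cdot\xi_2+\abs{\xi_1}\abs{\xi_2}}{\abs{\xi_1}^{1/2}\abs{\xi_2}^{1/2}} .
$$
We localize $\xi$, $\xi_1$ and $\xi_2$ dyadically. Let $\lambda$ be the smallest of the three sizes and $\mu$ the largest; two of the sizes are comparable to $\mu$. As coordinates we take the smallest frequency $k$ and one large frequency $l$. Then
$$
\abs{\partial_k^a\partial_l^{a'}q_j}\lesssim\lambda^{1/2}\mu\,\lambda^{-\abs{a}}\mu^{-\abs{a'}} .
$$
This is immediate, except for $q_1$ when $k=\xi_1$. In that case it follows from the identity $2(\xi\cdot\xi_2-\abs{\xi}\abs{\xi_2})=(\abs{\xi}-\abs{\xi_2})^2-\abs{\xi_1}^2$.

For $0\leq a_1\leq a_2$, one has $\sqrt{a_1}+\sqrt{a_2}-\sqrt{a_1+a_2}\geq(2-\sqrt2)\sqrt{a_1}$. With the triangle inequality, this gives $\abs{\phi}\gtrsim\lambda^{1/2}$. Moreover,
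$$
\abs{\partial_k^a\partial_l^{a'}\phi}\lesssim\abs{\phi}\,\lambda^{-\abs{a}}\mu^{-\abs{a'}} .
$$
This is clear if $\lambda\approx\mu$. If $\lambda\ll\mu$ and the two large square roots have the same sign, then $\abs{\phi}\approx\mu^{1/2}$. If they have opposite signs, their difference is $O(\lambda\mu^{-1/2})$, with the corresponding bounds on its derivatives.

Consequently, each dyadic piece of $q_j/\phi$ has an integrable Fourier transform, of norm $O(\mu)$. The corresponding piece of $B$ satisfies H\"older's inequalities with constant $O(\mu)$. We apply Bernstein's inequality to the lowest frequency, whether it is an input or the output. The piece is then bounded in $L^q$ by
$$
C\mu\,\lambda^{2/p}\langle\mu\rangle^{-2}\abs{f}_{W^{2,q}}\abs{g}_{W^{2,p}},
$$
whatever the order of the two arguments. This is summable over dyadic $\lambda\lesssim\mu$. \qed

\end{document}
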